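\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corA}{Corollary \ref{dualcor}}
\newtheorem*{corB}{Corollary \ref{surfacecor}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wH}{\widetilde H}
\newcommand{\wh}{\widehat}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Kum}{\operatorname{Kum}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ev}{\mathrm{ev}}

\title[Generalised Kummer varieties]{Poincar\'e Duality and Derived Equivalence for Generalised Kummer Varieties}
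\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the generalised Kummer varieties of two complex abelian surfaces are derived equivalent. As a consequence, those of an abelian surface and of its dual need not be, which answers a question of Namikawa. The proof uses the Weyl-equivariant Poincar\'e duality between the tori of $\mathrm{SU}_{n+1}$ and of its Langlands dual.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $A$ be a complex abelian surface, $\wh A$ its dual, and $\Kum_n(A)$ the generalised Kummer variety of dimension $2n\geq 4$. We give a necessary and sufficient condition for $\Kum_n(A)$ and $\Kum_n(B)$ to have equivalent derived categories.

The surfaces $A$ and $\wh A$ are derived equivalent \cite{Mu}, and their second cohomology lattices are Hodge isometric \cite{Sh}. Namikawa \cite{Na} observed that $\Kum_2(A)$ and $\Kum_2(\wh A)$ therefore have the same periods, and showed that they are not birational for a general $(1,3)$-polarised $A$. He asked whether they are derived equivalent. The analogous question has a positive answer for Kummer surfaces \cite{HLOY} and for Hilbert schemes of points \cite{Pl}. Magni \cite{Mag} gave a positive answer for $\Kum_n$ when $n$ is even and $A$ has a polarisation of exponent prime to $n+1$, a hypothesis which excludes Namikawa's example. Yang \cite{Ya} studied further which equivalences of surfaces lift. In the other direction, Frei, Honigs and Voight \cite{FH,FHV} used Galois actions to obstruct equivalences over non-closed fields. Such obstructions disappear over $\C$, where we know of no earlier negative result. We show that the answer is negative for Namikawa's own example, and that similar examples exist for every $n\geq2$.

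Our starting point is the duality of Niblo, Plymen and Wright \cite{NPW}. They show that the Poincar\'e bundle induces a Weyl-equivariant Poincar\'e duality between the maximal tori of Langlands dual groups, although these tori are usually not equivariantly homeomorphic. (The geometry of the two actions is compared further in \cite{MNPW}.) We use the holomorphic form of this duality for $\mathrm{SU}_{n+1}$, with $A$ in place of the circle. Since the root lattice is exchanged with the weight lattice, the dual of $\Kum_n(A)$ is the quotient stack of $\Kum_n(\wh A)$ by $\wh A[n+1]$. Line bundles on that stack give symmetries of the $K$-theory lattice of $\Kum_n(A)$. There are enough of them to control every other symmetry at the primes dividing $n+1$, and we find that at those primes an equivalence must preserve an orientation which distinguishes $A$ from $\wh A$.

We rely on Taelman's theorem that equivalences respect the Looijenga--Lunts--Verbitsky algebra \cite{Ta}. The strategy of bounding equivalences by a lattice in the extended Mukai space comes from his work and that of Beckmann \cite{Be} on the $K3^{[n]}$ type. Our orientation is a derived analogue of the character which cuts out the monodromy group in \cite{Mar}.

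\section{Statement of Results}

Throughout, $n\geq2$ and $N=n+1$. Equivalences are exact and $\C$-linear. We write $\NS(A)$ and $T(A)$ for the N\'eron--Severi and transcendental lattices. Following Orlov \cite{Or}, an isomorphism $A\times\wh A\to B\times\wh B$ is \emph{isometric} if it preserves the natural hyperbolic form on first homology.

Choose an isomorphism $H^1(A,\Z)\cong H^1(B,\Z)$ compatible with the complex orientations. It identifies $H^2(A,\Z)$ with $H^2(B,\Z)$. An isometry between these lattices then has a determinant, which does not depend on the choice.

\begin{theorem}\label{main}
For complex abelian surfaces $A$ and $B$ the following are equivalent.
\begin{enumerate}
\item[(i)] $D^b(\Kum_n(A))\cong D^b(\Kum_n(B))$.
\item[(ii)] There is an isometric isomorphism $A\times\wh A\to B\times\wh B$ which carries $\wh A[N]$ onto $\wh B[N]$.
\item[(iii)] There is a Hodge isometry $T(A)\to T(B)$ which, for every prime $p\mid N$, extends to an isometry $H^2(A,\Z_p)\to H^2(B,\Z_p)$ of determinant $1$.
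\end{enumerate}
\end{theorem}

The main content is that (i) implies (iii). The implication from (ii) to (i) is in the line of \cite{Mag,Ya}. We claim no originality for it, and include a proof to have it in this form.

\newcommand{\dualstatement}{Suppose that $\NS(A)=\Z h$ with $(h,h)=2d$. Then $\Kum_n(A)$ and $\Kum_n(\wh A)$ are derived equivalent if and only if $\gcd(d,n+1)=1$.}
\begin{corollary}\label{dualcor}
\dualstatement
\end{corollary}

Namikawa's example is the case $n=2$, $d=3$.

\newcommand{\surfacestatement}{If $\Kum_n(A)$ and $\Kum_n(B)$ are derived equivalent then so are $A$ and $B$. The converse fails for every $n\geq2$, even when the two Kummer varieties have Hodge isometric second cohomology lattices.}
\begin{corollary}\label{surfacecor}
\surfacestatement
\end{corollary}

\section{Background}

\subsection{The cohomology of a generalised Kummer variety}\label{coh}

Put $X=\Kum_n(A)$. For a symmetric form we write $Q(x)=\frac12(x,x)$. With the Beauville--Bogomolov form,
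\[
H^2(X,\Z)=H^2(A,\Z)\oplus\Z\delta,\qquad Q(\delta)=-N,\qquad \int_Xe^\lambda=\frac{N}{n!}Q(\lambda)^n,
\]
where $2\delta$ is the class of the exceptional divisor $\Delta$ \cite{Bea}. We have $b_1(X)=0$ and $b_3(X)=8$ \cite{GS}.

Let $\wH=\Q\alpha\oplus H^2(X,\Q)\oplus\Q\beta$, where $\alpha,\beta$ are isotropic, orthogonal to $H^2$, and $(\alpha,\beta)=-1$. For $e$ isotropic and $x\perp e$, the Eichler transvection is
\[
E(e,x)z=z+(x,z)e-(e,z)x-Q(x)(e,z)e .
\]
It is additive in $x$, and $E(e,x)=E(x,-e)$ when $x$ is also isotropic. We write $B_\lambda=E(\beta,\lambda)$.

Let $v(Z)=\operatorname{ch}(Z)\sqrt{\operatorname{td}}$ be the Mukai vector. The Mukai pairing is $b(x,y)=\int x^\vee y$, where $x^\vee=(-1)^{\lfloor j/2\rfloor}x$ on $H^j$. We use the following facts, for which see \cite{LL,Ve,GKLR,Ta,Be}.

\smallskip
(a) The Lefschetz operators and their duals generate a Lie algebra $\fg\cong\mathfrak{so}(\wH)$ acting on $H^*(X,\Q)$ and preserving $b$. Multiplication by $e^\lambda$ corresponds to $B_\lambda$. The central element $-1$ of $\Spin(\wH)$ acts as $(-1)^j$ on $H^j$.

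\smallskip
(b) The subring $SH$ generated by $H^2$ is an absolutely irreducible $\fg$-module of multiplicity one. It is an equivariant quotient of $\operatorname{Sym}^n\wH$. We write $\la w\ra$ for the image of $w^n$, normalised by $\la\alpha\ra=1$. The classes $\la y\ra$ with $y$ isotropic span $SH$, and
\begin{align}
\la a\alpha+\lambda+s\beta\ra&=a^n+a^{n-1}\lambda+(\text{terms of degree}\geq4),\label{rank}\\
b(\la y\ra,\la w\ra)&=\pm\frac N{n!}(y,w)^n\qquad(y\text{ isotropic}).\label{pair}
\end{align}

(c) The projection of $v(\cO_X)$ to $SH$ is $\la u\ra$, where $u=\alpha+\frac N4\beta$ \cite{Be}.

\smallskip
By (a) and $b_3=8$, the space $H^3$ is the spin representation of $\mathfrak{so}(H^2)$. As $H^1=0$, it generates an absolutely irreducible $\fg$-module $V$ of multiplicity one, on which $\Spin(\wH)$ acts faithfully.

It will be convenient to use the vectors
\[
\alpha_0=B_{-\delta/2}\,\alpha=\alpha-\tfrac12\delta-\tfrac N4\beta,\qquad \delta_0=B_{-\delta/2}\,\delta=\delta+N\beta .
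\]
Thus $u=\alpha_0+\frac12\delta_0$. Sending $1\mapsto\alpha_0$, $h\mapsto h$ and $[\mathrm{pt}]\mapsto\beta$ defines an isometry $j$ from the Mukai space $H^\ev(A,\Q)$ onto $\delta_0^\perp$.

\subsection{Symmetries of the $K$-theory lattice}

Fix a prime $p$. Let $\mathcal L\subset H^*(X,\Q_p)$ be the $\Z_p$-span of the Mukai vectors of topological $K$-theory classes, even and odd. Let $\wh K$ be the group of automorphisms of $\mathcal L$ which preserve parity and $b$ and normalise $\fg\otimes\Q_p$. Since $\dim\wH=9$, the automorphism group of $\fg\otimes\Q_p$ is $\SO(\wH\otimes\Q_p)$. We denote by $k$ the image there of $\hat k\in\wh K$, and by $K$ the image of $\wh K$. The group $K$ is compact.

A derived equivalence between hyperk\"ahler varieties acts on cohomology, and this action preserves the Mukai vectors of topological classes \cite{AT}, preserves the Mukai pairing \cite{Hu}, and intertwines the algebras $\fg$ \cite{Ta}. In particular autoequivalences of $X$ define elements of $\wh K$. So do monodromy operators and tensor products with topological line bundles.

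Write $U=H^2(A,\Z_p)$. It is a sum of three hyperbolic planes.

\begin{lemma}\label{basic}
Let $\hat k\in\wh K$.
\begin{enumerate}
\item[(i)] We have $\hat k\la w\ra=\pm\la kw\ra$, with a sign independent of $w$.
\item[(ii)] The element $k$ lifts to $\Spin(\wH\otimes\Q_p)$, and $\hat k$ acts on $V$ through such a lift.
\item[(iii)] The group $K$ contains the image of $\SL_4(\Z_p)$ acting on $U$, all $B_\lambda$ with $\lambda\in H^2(X,\Z_p)$, and $E(e,\delta)$ for isotropic $e\in U$.
\item[(iv)] We have $(kU,U)\subset\Z_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By multiplicity one, $\hat k$ preserves $SH$ and $V$. By Schur's lemma it acts on each as a scalar multiple of a lift of $k$ to $\Spin(\wH\otimes\overline\Q_p)$. The scalar is $\pm1$ because $b$ is preserved and is non-degenerate on both modules. This gives (i). On $V$ the sign can be absorbed into the lift, which is then $\Q_p$-rational because $V$ is faithful. This gives (ii).

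Varying the complex structure on the torus $A$ gives monodromy $\SL_4(\Z)$. By \cite{Mar}, the monodromy group of $H^2(X,\Z)$ contains every isometry of determinant $1$ which preserves the orientation of positive $3$-planes and acts trivially on the discriminant group. This includes $E(e,\delta)$. Taking closures gives (iii).

Elements of the $\Z_p$-span of the compact group $K$ have integral trace. Let $e_i,f_i$ be a hyperbolic basis of $U$. The operator $(E(e_2,e_1)-1)(E(e_3,f_2)-1)$ is $z\mapsto(e_3,z)e_1$. Multiplying on both sides by elements of $\SL_4(\Z_p)$, we see that the span of $K$ contains $z\mapsto(y',z)y$ for all $y,y'\in U$. The product of $k$ with this operator has trace $(ky,y')$, which proves (iv).
\end{proof}

\section{Equivariant Poincar\'e duality between $A\otimes\Gamma$ and $\wh A\otimes\Gamma^\vee$}

\subsection{The dual Kummer stack}

Let $\Gamma\subset\Z^N$ be the lattice of vectors with sum zero, $\Gamma^\vee$ its dual, and $W=S_N$. These are the cocharacter lattices of $\mathrm{SU}_N$ and $\mathrm{PSU}_N$, and their common Weyl group. The abelian variety $Y=A\otimes\Gamma$ has dual $Y^\vee=\wh A\otimes\Gamma^\vee$, and $X$ is a crepant resolution of $Y/W$.

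Let $I$ be the reduced fibre product of $X$ and $Y$ over $Y/W$, with projections $\pi_X,\pi_Y$. The map $\pi_X$ is finite and flat, and
\[
\Theta=(\pi_{X*}\mathbf L\pi_Y^*(-))^W:D^b_W(Y)\longrightarrow D^b(X)
\]
is an equivalence \cite{BKR,Ha,Me,Kr}. It takes $\cO_Y$ to $\cO_X$, and its twist by the sign character to $\cO_X(-\delta)$.

Let $\iota:H^*(Y,\Q)\to H^*(X,\Q)$ be the cohomological transform of $\Theta\circ\Ind$, where $\Ind$ is induction from the trivial group. It takes the class of a point to the class of a point. The class $\iota(1)=v(\pi_{X*}\cO_I)$ has rank $N!$. Its first Chern class is $-\frac{N!}2\delta$, because $\pi_X$ has $N!/2$ simple ramification points over a general point of $\Delta$. For $h\in H^2(A,\Q)$ let $h_Y$ be the sum of its pull-backs under the $N$ coordinate maps $Y\to A$. The projection formula gives $\iota(h_Yy)=h\,\iota(y)$.

We put a hat on the corresponding objects for $\wh A$, so that $\wh X=\Kum_n(\wh A)$ and $\wh Y=\wh A\otimes\Gamma$. The group $G=\wh A[N]$ acts on $\wh Y$ and $\wh X$ by diagonal translations, and it acts trivially on $H^2(\wh X)$. The next statement is the holomorphic counterpart of the duality in \cite{NPW}, and is no doubt familiar to experts.

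\begin{proposition}\label{dual}
There is an equivalence $D^b(X)\cong D^b_G(\wh X)$.
\end{proposition}

\begin{proof}
The normalised Poincar\'e bundle on $Y\times Y^\vee$ is $W$-equivariant, so it induces an equivalence $D^b_W(Y)\cong D^b_W(Y^\vee)$ \cite{Mu,Pl}. The inclusion $\Gamma\subset\Gamma^\vee$ gives $Y^\vee=\wh Y/G$, so the second category is $D^b_{W\times G}(\wh Y)$. Finally, the kernel of $\wh\Theta$ is $G$-equivariant.
\end{proof}

\subsection{The symmetries provided by the dual}

Choose an orthonormal basis of $\Gamma\otimes\C=\Gamma^\vee\otimes\C$. It identifies $H^*(Y,\C)$ with $H^*(A,\C)^{\otimes n}$, in such a way that $e^{h_Y}=(e^h)^{\otimes n}$.

\begin{proposition}\label{sym}\leavevmode
\begin{enumerate}
\item[(i)] For isotropic $w\in H^\ev(A,\C)$ we have $\iota(w^{\otimes n})=N!\,\la jw\ra$.
\item[(ii)] The group $K$ contains $E(\alpha_0,Nh+z\delta_0)$ for all $h\in U$ and $z\in\Z_p$.
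\item[(iii)] The group $K$ contains the element $\sigma$ which fixes $\delta_0$ and is $-1$ on $\delta_0^\perp$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J:H^*(\wh X)\to H^*(X)$ be the transform of induction $D^b(\wh X)\to D^b_G(\wh X)$ followed by the equivalence of Proposition \ref{dual}. Then $J\hat\iota$ is the composite of the push-forward along $\wh Y\to Y^\vee$, the inverse Fourier transform, and $\iota$. In our basis the push-forward is a scalar. The first Chern class of the Poincar\'e bundle is the sum of $n$ copies of the one for $A$. Hence, for a constant $c\neq0$,
\begin{equation}\label{fourier}
J\hat\iota(\hat w^{\otimes n})=c\,\iota\big((\cF\hat w)^{\otimes n}\big).
\end{equation}
Here $\cF:H^\ev(\wh A)\to H^\ev(A)$ is the Fourier isometry, which exchanges $1$ and $[\mathrm{pt}]$ and preserves $H^2$.

Tensoring with a $G$-linearised line bundle of class $\lambda$ on $\wh X$ gives an autoequivalence $D_\lambda$ of $D^b(X)$, and $D_\lambda J=Je^\lambda$ on cohomology. We may take $\lambda=\hat\delta$. We may also take $\lambda=N\eta$ with $\eta\in\NS(\wh A)$ primitive and ample. Indeed, the line bundle of class $\eta$ is $G$-invariant, and the obstruction to linearising it lies in $H^2(G,\C^\times)$, which is killed by $N$.

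(i) By \eqref{fourier}, $J\hat\iota(1)$ is a non-zero multiple of the point class, hence of $\la\beta\ra$. By Lemma \ref{basic}(i), its image under $D_{N\eta}$ is a multiple of $\la y\ra$ for some isotropic $y$. On the other hand $\cF e^{N\eta}$ is a non-zero multiple of some $e^h$. So \eqref{fourier} shows that this image is a non-zero multiple of $e^h\iota(1)$. It follows that $\iota(1)$ is a multiple of $\la y'\ra$ with $y'$ isotropic. Comparing its rank and first Chern class with \eqref{rank} gives $\iota(1)=N!\la\alpha_0\ra$. Multiplication by $e^h$ now proves (i) for $w=e^h$. The general case follows by homogeneity and Zariski density.

(ii) Apply (i) to both $A$ and $\wh A$. Then \eqref{fourier} says that $J\la\hat\jmath\hat w\ra=c\la j\cF\hat w\ra$ for isotropic $\hat w$. Let $\mathcal C$ be the cone of classes $\la y\ra$ with $y\in\wH\otimes\C$ isotropic, and define $\wh{\mathcal C}$ likewise. Since $D_{\hat\delta}$ preserves $\mathcal C$, the map $J$ takes $\la B_{\hat h+m\hat\delta}\hat\alpha_0\ra$ into $\mathcal C$ for all $\hat h\in H^2(\wh A,\Q)$ and $m\in\Z$. By density $J\wh{\mathcal C}\subset\mathcal C$.

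Composing $J$ with its adjoint gives $\sum_{g\in G}g^*$, which is $|G|$ on $SH(\wh X)$. So $J$ is injective there, and restricts to an isomorphism $SH(\wh X)\to SH(X)$ which identifies the two projective quadrics. An isomorphism of quadrics is induced by a similitude $\gamma$ of the underlying quadratic spaces. We may scale it so that $\gamma\hat\jmath=j\cF$. Then $\gamma$ is an isometry, $\gamma\hat\beta=\alpha_0$ and $\gamma\hat\delta_0=\pm\delta_0$.

The image of $D_\lambda$ in $K$ is determined by its action on the quadric, so it is $\gamma B_\lambda\gamma^{-1}=E(\alpha_0,\gamma\lambda)$. Thus $K$ contains $E(\alpha_0,\pm\delta_0)$ and $E(\alpha_0,N\cF\eta)$. The class $\cF\eta$ is primitive, so its $\SL_4(\Z_p)$-orbit spans $U$. This proves (ii).

(iii) Tensoring with the sign character is an autoequivalence of $D^b_W(Y)$ which fixes induced objects. By (i), its image in $K$ is $\pm1$ on $\delta_0^\perp$. It is not the identity, because it takes $\cO_X$ to $\cO_X(-\delta)$. As it has determinant $1$, it equals $\sigma$.
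\end{proof}

For $Z\in\mathcal L$ even, the components of degree $0$ and $2$ are integral, being a rank and a first Chern class. The next lemma is the corresponding statement on the dual side.

\begin{lemma}\label{int}
For even $Z\in\mathcal L$ and $h\in U$ we have $b(\iota(1),Z)\in\Z_p$ and $b(\iota(h_Y),Z)\in nN\Z_p$.
\end{lemma}

\begin{proof}
The right adjoint of $\Theta\circ\Ind$ is $\Theta^{-1}$ followed by forgetting the linearisation. Its cohomological transform takes $Z$ to a $W$-invariant class $Z_Y$. This class is integral, because the Chern character of a torus is integral. We have $b(\iota(y),Z)=\int_Yy^\vee Z_Y$, which gives the first claim.

The component of $Z_Y$ of degree $4n-2$ is dual to an invariant element of $H_2(Y,\Z_p)$. Any such element has the form $\zeta\otimes t$, where $\zeta\in H_2(A,\Q_p)$ and $t=\sum\rho\otimes\rho$, the sum being over the positive roots $\rho\in\Gamma$. The tensor $t$ is primitive in $\Gamma\otimes\Gamma$: on the images in $\Gamma^\vee$ of two distinct basis vectors of $\Z^N$ it takes the value $-1$. Hence $\zeta$ is integral. The pairing with $h_Y$ is $h(\zeta)\sum(\rho,\rho)=nN\,h(\zeta)$.
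\end{proof}

\section{The group $K$ at a prime dividing $n+1$}

In this section $p\mid N$. Let $R$ be the $\Q_p$-span of $\alpha_0,\delta_0,\beta$, so that $\wH\otimes\Q_p=U\otimes\Q_p\oplus R$.

\subsection{The transvections in $K$}

For a primitive isotropic $e\in U$ put
\[
L=\{x\in R: E(e,x)\in K\}.
\]
This is a $\Z_p$-module. It does not depend on $e$, since $\SL_4(\Z_p)$ is transitive on such vectors.

\begin{proposition}\label{L}
We have $L=\Z_pN\alpha_0\oplus\Z_p\delta_0\oplus\Z_p\beta$. In particular $Q(L)\subset N\Z_p$.
\end{proposition}

\begin{proof}
The three vectors lie in $L$ by Lemma \ref{basic}(iii) and Proposition \ref{sym}(ii). Conversely, let $x=m\alpha_0+z\delta_0+s\beta\in L$, and choose an isotropic $f\in U$ with $(e,f)=1$.

\emph{Line bundles.} Apply a lift of $E(e,x)$ to $\cO_X$ and to the line bundle of class $f$. The projections of these classes to $SH$ are $\la u\ra$ and $\la u+f\ra$, and
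\begin{align*}
E(e,x)u&=u+(x,u)e,\\
E(e,x)(u+f)&=u+f-x+\big((x,u)-Q(x)\big)e .
\end{align*}
By \eqref{rank} and the integrality of first Chern classes,
\begin{equation}\label{c1}
s+Nz\in\Z_p,\qquad\text{and}\qquad z-\tfrac m2\in\Z_p\ \text{ if $1-m$ is a unit}.
\end{equation}
In particular $z\in\Z_p$ when $m=0$. Conjugation by $\sigma$ shows that $L$ is stable under the reflection in $\delta_0$. So $2z\delta_0\in L$, and hence $2z\in\Z_p$ in all cases.

\emph{The skyscraper sheaf.} Let $Z=v(\Theta\cO_0)$, where $\cO_0$ is the skyscraper sheaf at the origin of $Y$. For isotropic $y$ put $F(y)=N!\,b(\la y\ra,Z)$. Then $F(\alpha_0)=\chi(\cO_Y,\cO_0)=1$.

The class $Z$ is supported on a fibre of $X\to Y/W$. It is therefore killed by $H^2(A)$, and $F$ is invariant under $B_h$ for all $h\in H^2(A,\Q_p)$. Let $y_1,y_2$ be the coefficients of $\alpha_0,\delta_0$ in $y$. If $y_1\neq0$, some $B_h$ moves $y$ to $y_1B_{(y_2/y_1)\delta_0}\alpha_0$. So $F(y)=y_1^nP(y_2/y_1)$ for a polynomial $P$ with $P(0)=1$.

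Let $Z'\in\mathcal L$ be the image of $Z$ under a lift of $E(e,x)$. By Proposition \ref{sym}(i),
\[
\pm\,b(\iota(e^{tf_Y}),Z')=F\big(E(e,-x)(\alpha_0+tf)\big)=(1+tm)^nP\Big(\frac{tz}{1+tm}\Big).
\]
By Lemma \ref{int}, the coefficient of $t$ lies in $nN\Z_p$. Thus
\begin{equation}\label{dualc1}
\frac mN+\kappa z\in\Z_p,\qquad\text{where }\kappa=\frac{P'(0)}{nN}.
\end{equation}
Taking $x=\delta_0$ shows that $\kappa\in\Z_p$.

\emph{Conclusion.} If $z\in\Z_p$, then \eqref{c1} and \eqref{dualc1} give $s\in\Z_p$ and $m\in N\Z_p$, as required. Otherwise $p=2$, $2z$ is a unit, $s\in\Z_2$ and $m\in\frac N2\Z_2$. If $m$ is even, this contradicts \eqref{c1}. If $m$ is odd, then $N/2$ is odd and $Q(x)=-ms-Nz^2$ is not integral. This contradicts Lemma \ref{basic}(iv), since $(E(e,x)f,f)=-Q(x)$.
\end{proof}

For $k\in K$ and $y\in U$ write $ky=k_Uy+k_Ry$, with $k_Ry\in R$. By Lemma \ref{basic}(iv), $k_U$ is an endomorphism of $U$.

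\begin{lemma}\label{straighten}
If $k_U$ is invertible, then $K$ contains an element which preserves $U$ and whose restriction to $U$ is congruent to $k_U$ modulo $p$.
\end{lemma}

\begin{proof}
We first show that $k_RU\subset L$. Let $e\in U$ be primitive and isotropic, and put $y=ke$. Intersecting $(k_Ue)^\perp$ with a maximal isotropic summand of $U$, we find a totally isotropic summand $\Pi$ of rank $2$ orthogonal to $y$. Now $k_U(e^\perp\cap U)$ is a summand of rank $5$, so it is not orthogonal to $\Pi$ modulo $p$. Hence there are $e'\in e^\perp\cap U$ and a basis $e_1,e_2$ of $\Pi$ such that $z=ke'$ satisfies $(z,e_1)=1$ and $(z,e_2)=0$.

The element $E(y,z)=kE(e,e')k^{-1}$ lies in $K$. So does its conjugate by $E(e_2,e_1)$, which is $E(y,z+e_2)$. Therefore $K$ contains
\[
E(y,e_2)=E(e_2,-k_Ue)\,E(e_2,-k_Re).
\]
The first factor comes from $\SL_4(\Z_p)$, so $k_Re\in L$. The vectors $e$ span $U$, which proves the claim.

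Suppose that $k_RU\subset p^iL$ with $i\geq0$. Multiply $k$ on the left by a product of elements $E(e,x_e)$, where $e$ runs through a hyperbolic basis of $U$ and $x_e\in p^iL$. Since $Q(L)\subset p\Z_p$, this leaves $k_U$ unchanged modulo $p^{i+1}$, and changes $k_R$ by $-\sum_e(e,k_U(\cdot))x_e$ modulo $p^{i+1}L$. As $k_U$ is invertible, we can choose the $x_e$ so that the new $k_R$ takes values in $p^{i+1}L$. Iterating gives a sequence in the compact group $K$, and any limit point has the required properties.
\end{proof}

\subsection{The third cohomology}

Let $\Xi\subset X\times A$ be the universal subscheme. The correspondence $\cO_\Xi$ maps $K^1(A)=H^3(A,\Z)\oplus H^1(A,\Z)$ to $K^1(X)$. Taking the degree $3$ part of the Chern character gives maps $\mu$ on $H^3(A)$ and $\nu$ on $H^1(A)$, with values in $H^3(X,\Q)$.

By Riemann--Roch, $\mu(x)$ is the pull-back of the class $\sum_i\ell_i^*x$ on $Y/W$, where $\ell_i:Y\to A$ are the coordinates. Also $\nu(y)$ is $-\frac12$ times the push-forward, from a resolution of $\Delta$, of the pull-back of $y$ along the position of the double point. These classes were studied by O'Grady \cite{OG}. We prove the statement that we need.

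\begin{lemma}\label{H3}
The degree $3$ parts of Mukai vectors of classes in $K^1(X)$ form the lattice $\mu H^3(A,\Z)\oplus\nu H^1(A,\Z)$. For $h\in H^2(A,\Q)$,
\begin{align*}
\int_X\mu(x)\mu(x')e^h&=\pm\frac{1}{(N-3)!}\,Q(h)^{n-2}\,h(x^*\wedge x'^*),\\
\int_X\nu(y)\nu(y')e^h&=\pm\frac{N}{(N-3)!}\,Q(h)^{n-2}\,(yy',h),
\end{align*}
where $x^*\in H_1(A)$ is Poincar\'e dual to $x$.
\end{lemma}

\begin{proof}
Consider a loop in the general part of the image of $\Delta$ in $Y/W$. The $\mathbb P^1$-bundle over it is a $3$-cycle in $X$ on which $\mu(x)$ vanishes. Since $\Delta\cdot\mathbb P^1=-2$, the value of $\nu(y)$ on this cycle is the value of $y$ on the loop traced by the double point. As $N\geq3$, every class in $H_1(A,\Z)$ arises in this way.

On the free locus of $Y$, the class $\mu(x)+\nu(y)$ pulls back to $\sum\ell_i^*x$. The complement of this locus has real codimension $4$, so every $3$-cycle of $Y$ can be moved into it. Restricting to the subtorus of points $(t_1,t_2,-t_1-t_2,0,\dots,0)$ shows that $\sum\ell_i^*x$ is integral only if $x$ is.

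It follows that $\mu\oplus\nu$ is injective, and hence is a rational isomorphism because $b_3=8$. It also follows that $\mu(x)+\nu(y)$ is integral only if $x$ and $y$ are. The degree $3$ part of the Chern character of a class in $K^1(X)$ is integral. This proves the first claim.

For the integrals we may assume $Q(h)\neq0$. Let $M$ be a positive definite lattice of rank $r$ and discriminant $D$, and let $h_M\in H^2(A\otimes M)$ be the class defined by $h$ and the form on $M$. Then $\int e^{h_M}=D^2Q(h)^r$. After dividing by this number, the integral of a product of degree one classes against $e^{h_M}$ is given by Wick's rule. The contraction of $\ell^*y$ with $\ell'^*y'$ is $(\ell,\ell')(yy',h)/Q(h)$.

For $\mu$ take $M=\Gamma$, so that $D=N$, $(\ell_i,\ell_i)=1-\frac1N$, and $(\ell_i,\ell_{i'})=-\frac1N$ for $i\neq i'$. Terms with a contraction inside $x$ or inside $x'$ cancel, because $\sum\ell_i=0$. The remaining terms give
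\[
\sum_{i,i'}(\ell_i,\ell_{i'})^3=\frac{(N-1)(N-2)}N
\]
times a $3\times3$ minor of the skew form $(yy',h)/Q(h)$. Up to sign this form is the inverse of $h$, so the minor is $\pm h(x^*\wedge x'^*)/Q(h)^2$. Multiplying by $N^2Q(h)^n/N!$ gives the first formula.

For $\nu$ take $M=\{2t+t_3+\dots+t_N=0\}$ with the form $2t^2+\sum t_i^2$. Here $r=n-1$, $D=2N$ and $(t,t)=\frac12-\frac1N$. The image of $\Delta$ in $Y/W$ is birational to $(A\otimes M)/S_{N-2}$. On this quotient $t^*y\cdot h_M^{2n-3}$ is dual to a rational $1$-cycle, so the evaluation in the first paragraph gives
\[
\int_X\nu(y)\nu(y')e^h=\pm\frac1{2(N-2)!}\int_{A\otimes M}t^*y\;t^*y'\,e^{h_M}.
\]
The last integral is $2N(N-2)Q(h)^{n-2}(yy',h)$.
\end{proof}

\subsection{The orientation}

\begin{theorem}\label{orient}
If $k\in K$ preserves $U$, then $k|_U$ has determinant $1$.
\end{theorem}

\begin{proof}
Suppose that $k|_U$, and hence also $k|_R$, has determinant $-1$. Conjugating transvections by $k$ shows that $kL=L$.

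\emph{The case $N=3$.} Here $p=3$. The lattice $U$ is unimodular, and $L$ is a unimodular lattice with its form multiplied by $3$. So $k|_U$ is a product of reflections in vectors with $Q$ a unit, and $k|_R$ is a product of an odd number of reflections in vectors with $Q$ of valuation one. The spinor norm of $k$ therefore has odd valuation. This contradicts Lemma \ref{basic}(ii).

\emph{The case $N\geq4$.} We first arrange that $k$ fixes the line through $\beta$. Using Proposition \ref{L}, write
\[
k(N\alpha_0)=c_1N\alpha_0+c_2\delta_0+c_3\beta,\qquad k\beta=d_1N\alpha_0+d_2\delta_0+d_3\beta
\]
with coefficients in $\Z_p$. Since $(k\delta_0,L)=(\delta_0,L)=2N\Z_p$, the coefficient of $\beta$ in $k\delta_0$ lies in $2\Z_p$. Hence $(\alpha_0,ku)\in-c_3/N+\Z_p$.

By Proposition \ref{sym}(i), \eqref{pair} and Lemma \ref{int},
\[
N^2(\alpha_0,ku)^n=\pm\,b\big(\iota(1),\hat k\,v(\cO_X)\big)\in\Z_p .
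\]
As $n\geq3$, this forces $p\mid c_3$. Isotropy gives $c_1c_3+c_2^2=0$, so $p\mid c_2$. The relation $(k(N\alpha_0),k\beta)=-N$ reads $c_1d_3+c_3d_1+2c_2d_2=1$, so $d_3$ is a unit. Since $k\beta$ is isotropic,
\[
k\beta=d_3\,E\big(\alpha_0,(d_2/d_3)\delta_0\big)\beta .
\]
This transvection lies in $K$ by Proposition \ref{sym}(ii), and it is the identity on $U$. Multiplying $k$ by its inverse, we may assume that $k\beta=d_3\beta$.

Now $\hat k$ normalises the algebra $\mathfrak n$ of multiplications by $H^2(X)$. For $h\in U$ it conjugates multiplication by $h$ to multiplication by $d_3\,kh$. The space $H^3$ is the quotient of $H^{\mathrm{odd}}$ by $\mathfrak nV$ and the other isotypic components. So $\hat k$ acts on $H^3$, and it preserves the $p$-adic completion of the lattice in Lemma \ref{H3}. The form
\[
\Omega_h(\psi,\psi')=\int_X\psi\psi'e^h\qquad(\psi,\psi'\in H^3)
\]
is $\pm b(\psi,h^{2n-3}\psi')/(2n-3)!$, and can be computed on any lifts of $\psi,\psi'$ to $H^{\mathrm{odd}}$. Therefore $\Omega_{d_3kh}(\hat k\psi,\hat k\psi')=\Omega_h(\psi,\psi')$.

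Under $\mathfrak{so}(U)\cong\mathfrak{sl}_4$, the space $H^3$ is the sum of the two half-spin representations. By Lemma \ref{basic}(ii) these are stable under the monodromy group $\SL_4(\Z)$, so they are the images of $\mu$ and $\nu$. An isometry of $U$ of determinant $-1$ exchanges the half-spin representations. Hence $\hat k$ carries $\mu H^3(A,\Z_p)$ onto $\nu H^1(A,\Z_p)$.

It follows that the values of the forms $\Omega_h$, for $h\in U$, generate the same fractional ideal on these two lattices. By Lemma \ref{H3} the two ideals differ by the factor $N$. This is a contradiction, since $p\mid N$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We will use two standard extension theorems. First, an isometry between primitive sublattices of an even unimodular $\Z_p$-lattice extends to the whole lattice \cite{Kn}. Second, the same holds over $\Z$ when the orthogonal complement contains a hyperbolic plane \cite{Ni}.

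\subsection{Proof that (i) implies (iii)}

The orientation-preserving identification of $H^1(A,\Z)$ with $H^1(B,\Z)$ exhibits $A$ and $B$ as members of a connected family of complex tori. Use parallel transport to identify the cohomology of their Kummer varieties. An equivalence then defines an element $g\in\SO(\wH)$ which lies in $K$ for every prime.

Equivalences preserve the grading of Dolbeault cohomology by the difference of the two degrees, and this grading is given by an element of $\fg\otimes\C$. So $g$ is a Hodge isometry, and maps $T(A)\otimes\Q$ onto $T(B)\otimes\Q$. By Lemma \ref{basic}(iv), $gT(A)$ pairs integrally with $H^2(B,\Z)$, so $gT(A)\subset T(B)$. The same applies to $g^{-1}$. Thus $g$ restricts to a Hodge isometry $\varphi:T(A)\to T(B)$.

Let $p\mid N$, and extend $\varphi$ to an isometry $\psi$ of $U$. If $\NS(A)$ contains a vector with $Q$ prime to $p$, we can compose $\psi$ with the reflection in that vector to make its determinant $1$.

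Suppose then that $Q(\NS(A))\subset p\Z$, and use bars for images in $U/pU$. The subspace $\overline{\NS(A)}$ is totally singular. It is the orthogonal complement of $\overline{T(A)}$, and is therefore contained in it.

We claim that $g_U$ is invertible. For $y\in U$ and $t\in T(A)$ we have $(g_Uy,\varphi t)=(y,t)$. So if $g_Uy\equiv0$ modulo $p$, then $\bar y\in\overline{\NS(A)}\subset\overline{T(A)}$. On $\overline{T(A)}$ the map $g_U$ agrees with $\varphi$, which is injective, so $\bar y=0$.

Lemma \ref{straighten} and Theorem \ref{orient} now give an isometry $r$ of $U$, of determinant $1$, with $r\equiv g_U$ modulo $p$. The reduction of $\psi^{-1}r$ fixes $\overline{T(A)}$ pointwise. This subspace contains every maximal totally singular subspace through $\overline{\NS(A)}$. So $\psi^{-1}r$ preserves each of the two families of maximal totally singular subspaces, and hence has determinant $1$. Therefore $\det\psi=1$.

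\subsection{Proof that (iii) implies (ii)}

Let $\varphi$ be as in (iii), with extensions $\psi_p$. Extend $\varphi$ to an isometry $F_0:H^\ev(A,\Z)\to H^\ev(B,\Z)$, which is automatically a Hodge isometry. After composing with reflections in the vectors $1\pm[\mathrm{pt}]$, we may assume that $F_0$ has determinant $1$ and trivial spinor norm.

For $p\mid N$, extend $\psi_p$ to $\psi_p':H^\ev(A,\Z_p)\to H^\ev(B,\Z_p)$ by $1\mapsto c_p^{-1}$ and $[\mathrm{pt}]\mapsto c_p[\mathrm{pt}]$. Choose the unit $c_p$ so that the spinor norm of $\psi'_p$ is trivial. Then $F_0^{-1}\psi'_p$ fixes $T(A)$ pointwise and lifts to $\Spin(T(A)^\perp\otimes\Q_p)$.

The lattice $T(A)^\perp$ is indefinite of rank at least $3$. By strong approximation there is an element $\gamma\in\Spin(T(A)^\perp\otimes\Q)$ which preserves $H^\ev(A,\Z)$ and is congruent to $F_0^{-1}\psi'_p$ modulo $N\Z_p$ for each $p\mid N$. Then $F=F_0\gamma$ is a Hodge isometry with determinant $1$ and trivial spinor norm. Modulo $N$, it sends $[\mathrm{pt}]$ to a unit multiple of $[\mathrm{pt}]$.

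The spin group of the lattice $H_1(A\times\wh A,\Z)=H_1(A,\Z)\oplus H^1(A,\Z)$ acts on $H^\ev(A,\Z)$ by a half-spin representation. By triality, its image consists of all isometries with determinant $1$ and trivial spinor norm \cite{GLO,Mar}. A lift of $F$ therefore gives an isometry
\[
f:H_1(A\times\wh A,\Z)\to H_1(B\times\wh B,\Z).
\]
The lift intertwines the circle actions defining the Hodge structures, because a one-parameter group lifts uniquely to the double cover. So $f$ comes from an isometric isomorphism of abelian varieties. Finally, $\wh A[N]=H^1(A,\Z/N)$ is the annihilator of $[\mathrm{pt}]$ modulo $N$ under Clifford multiplication. Hence $f(\wh A[N])=\wh B[N]$.

\subsection{Proof that (ii) implies (i)}

We use the following results of Orlov \cite{Or}. Every equivalence between abelian varieties has a shifted simple sheaf as its kernel, and induces an isometric isomorphism. Every isometric isomorphism arises in this way, and it determines the equivalence up to translations, twists by $\operatorname{Pic}^0$, and shifts.

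Let $\cE$ be a sheaf on $A\times B$ inducing the isomorphism $f$ of (ii), and write $P_\xi$ for the line bundle corresponding to $\xi$. For $\xi\in G=\wh A[N]$ there are isomorphisms
\[
\cE\otimes(P_\xi^{-1}\boxtimes P_{f\xi})\cong\cE .
\]
They compose up to a $2$-cocycle. Since $N$ kills $H^2(G,\C^\times)$, we may choose them so that this cocycle takes values in the $N$-th roots of unity. The cocycle then disappears on $\cE^{\boxtimes N}$. Hence $\cE^{\boxtimes N}$ gives an equivalence $D^b(A^N)\cong D^b(B^N)$ which is equivariant for $W\times G$, where $\xi$ acts by tensoring with $P_\xi^{\boxtimes N}$ on the source and with $P_{f\xi}^{\boxtimes N}$ on the target.

The bundle $P_\xi^{\boxtimes N}$ is the pull-back of $P_\xi$ under the sum map. So the $G$-equivariant category of $A^N$ is the derived category of the pull-back, along the sum map, of the covering $N:A\to A$. This pull-back is $A\times(A\otimes\Gamma)$. We obtain a $W$-equivariant equivalence
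\[
D^b(A\times(A\otimes\Gamma))\cong D^b(B\times(B\otimes\Gamma)).
\]

Its isometric isomorphism commutes with $W$, so it preserves the trivial and standard isotypic factors. The kernel is therefore, up to shift, a product $\cE_1\boxtimes\cE_2$ of kernels of equivalences. The group $W$ acts trivially on $A\times B$ and $\cE_1$ is simple. So $\cE_2=\mathrm{pr}_{2*}\mathcal Hom(\mathrm{pr}_1^*\cE_1,\cE_1\boxtimes\cE_2)$ inherits a $W$-linearisation. By \cite{Pl} it induces an equivalence $D^b_W(A\otimes\Gamma)\cong D^b_W(B\otimes\Gamma)$. Applying $\Theta$ on both sides completes the proof. \qed

\section{Dual abelian surfaces}

We now return to Namikawa's question. The composite $H^2(A,\Z)\cong H^2(A,\Z)^*\cong H^2(\wh A,\Z)$ is Shioda's Hodge isometry $s$ \cite{Sh}. In dual oriented bases it is the Hodge star on $\Lambda^2\Z^4$, so $\det s=-1$.

\begin{corA}
\dualstatement
\end{corA}

\begin{proof}
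The lattice $T(A)$ has odd rank $5$, so its only Hodge isometries are $\pm1$. The Hodge isometries $T(A)\to T(\wh A)$ are therefore the restrictions of $\pm s$.

Let $p\mid N$. Any extension of $\pm s|_{T(A)}$ to $H^2(A,\Z_p)$ is the composite of $\pm s$ with either the identity or the reflection in $h$. Both $s$ and $-s$ have determinant $-1$, so an extension of determinant $1$ exists exactly when this reflection is $p$-integral. The reflection is $x\mapsto x-(x,h)h/d$, and $h$ is primitive in a unimodular lattice. So it is $p$-integral exactly when $p\nmid d$. Now apply Theorem \ref{main}.
\end{proof}

\begin{corB}
\surfacestatement
\end{corB}

\begin{proof}
The first statement follows from condition (ii) of Theorem \ref{main} and Orlov's criterion. For the second, take $A$ of Picard rank one with a polarisation of type $(1,n+1)$, and let $B=\wh A$. The surfaces are derived equivalent by \cite{Mu}. The map $s$, extended by $\delta\mapsto\hat\delta$, is a Hodge isometry between the second cohomology lattices of their Kummer varieties. By Corollary \ref{dualcor} these varieties are not derived equivalent.
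\end{proof}

Theorem \ref{main} concerns the varieties $\Kum_n(A)$ themselves. We make no claim about a classification of all their deformations.

\end{document}
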